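\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{remn}{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fT}{\mathfrak{T}}
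\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Dense orbits of \'etale endomorphisms]{The Kawaguchi--Silverman
conjecture for \'etale endomorphisms with good reduction in positive
characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that heights along a Zariski dense orbit grow exactly like the
degrees of the iterates, for every \'etale endomorphism of a projective
variety with everywhere good reduction over a function field over
$\overline{\FF}_p$. This proves the Kawaguchi--Silverman conjecture for
these maps, and in particular for all automorphisms defined over a
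finite field, in any dimension. The main step is geometric: over
$\overline{\FF}_p$, a nef divisor which is numerically trivial on all
the iterates of a subvariety is numerically trivial on the Zariski
closure of their union.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraic closure of the prime field $\FF_p$. Our subject
is the orbits of an \'etale endomorphism $f$ of a projective variety
over $k$, or over a function field over $k$. We consider three
questions about Zariski dense orbits.
\begin{enumerate}
\item[(A)] Can a non-zero nef class vanish on every member of a dense
orbit of subvarieties?
\item[(B)] Do the heights along a dense orbit of points grow as fast as
the degrees of the iterates of $f$?
\item[(C)] Can a dense orbit of points return to a curve infinitely
often?
\end{enumerate}

Over $\CC$, Nakayama and Zhang \cite{NZ} reduce \'etale endomorphisms,
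granted good minimal models, to self-maps of abelian varieties and of
weak Calabi--Yau varieties. Reductions of this kind have become the
principal approach to (B) (cf.\ \cite{LS}, \cite{MZ}). Their limitation
is that they do not simplify an automorphism of a Calabi--Yau or a
rationally connected variety, and these are the cases that have
resisted. We give an argument which needs no classification, no minimal
model theory, and no assumption on singularities. Theorems A, B, and C
answer the three questions in this order.

\subsection{Nef classes}

\begin{thmA}
Let $f$ be an \'etale endomorphism of a projective variety $X$ over
$k$, let $V\subset X$ be a closed subvariety, and let $Z$ be the
Zariski closure of $\bigcup_{j\ge0}f^j(V)$. If a nef $\RR$-Cartier
divisor $D$ on $X$ is numerically trivial on $f^j(V)$ for every
$j\ge0$, then $D$ is numerically trivial on $Z$.
\end{thmA}

\begin{remn}\hfill
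\begin{enumerate}
\item The statement is false over $\CC$. For an elliptic curve $A$ and a
non-torsion point $a\in A$, take $X=A\times\PP^1$, $f(y,z)=(y+a,z)$,
$V=\{0\}\times\PP^1$, and $D=V$.
\item By \cite[Theorem 2.4]{BCE}, a nef line bundle is numerically
trivial once any two points are joined by a chain of curves of degree
zero. That criterion rests on algebraic families of curves. In
Theorem~A only countably many subvarieties are given, and they may all
be rigid. Lesieutre and Ottem \cite{LO} show that, over $\CC$, the
curves on which a nef divisor vanishes can indeed form a countably
infinite set.
\end{enumerate}
\end{remn}

\subsection{Heights}\label{subsect:heights}

Let $S$ be a normal projective variety over $k$ of dimension $s\ge1$,
with function field $K$. Let $\pi\colon\cX\to S$ be a surjective
morphism from a projective variety whose generic fiber $X$ is
geometrically integral of positive dimension, and let $f$ be an \'etale
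endomorphism of $\cX$ with $\pi\circ f=\pi$. We then say that the
induced endomorphism of $X$ has \emph{everywhere good reduction}. We do
not require $\cX$ or $\pi$ to be smooth. Every \'etale endomorphism
of a projective variety $X_0$ over a finite field is an example, with
$\cX=(X_0)_k\times S$ and $S$ arbitrary.

Fix ample divisors $H$ on $\cX$ and $Q$ on $S$. The height of a point
$y\in X(\overline K)$, with closure $V_y\subset\cX$, and the degree of
$f^n$ are
\[ h(y)=\frac{H\cdot(\pi^*Q)^{s-1}\cdot V_y}{[K(y):K]},\qquad
\deg_H(f^n)=(f^n)^*H\cdot H^{\dim\cX-1}. \]
By linear algebra, $\deg_H(f^n)\asymp n^{\ell}\delta_f^{\,n}$ for an
integer $\ell\ge0$, where $\delta_f$ is the spectral radius of $f^*$ on
$N^1(\cX)$. The number $\delta_f$ is also the first dynamical degree of
$f$ on $X$. This follows from the product formula of \cite{Da},
\cite{Tr}; its complex analogue is \cite[Theorem~D]{NZ}.

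\begin{thmB}
In the situation above, let $y\in X(\overline K)$ be a point whose
forward orbit is Zariski dense in $X$. Then there is a constant $C>0$
such that
\[ C^{-1}\deg_H(f^n)\le h(f^n(y))\le C\deg_H(f^n)
\quad\text{for all }n\ge0. \]
In particular, the arithmetic degree
$\alpha_f(y)=\lim_{n\to\infty}h(f^n(y))^{1/n}$ equals $\delta_f$.
\end{thmB}

\begin{remn}\hfill
\begin{enumerate}
\item The equality $\alpha_f(y)=\delta_f$ for dense orbits was
conjectured over number fields by Kawaguchi and Silverman \cite{KS},
\cite{Si14}. Among the known cases are endomorphisms of surfaces
(\cite{Ka}, \cite{MSS1}, \cite{MZ}), of abelian varieties \cite{Si17},
and of hyper-K\"ahler varieties \cite{LS}; see the survey \cite{Ma}.
The conjecture is false over function fields of characteristic zero
\cite{MSS2}.
\item In positive characteristic, Dimitrov \cite{Di} proved a weak form
for additive polynomial maps. Zhou \cite{Zh} formulated the conjecture
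over finitely generated fields and proved it for endomorphisms at
purely transcendental points. We know of no earlier result, over any
field, which covers all dense orbits of arbitrary automorphisms in
dimension three or more.
\item Theorem~B also determines the polynomial factor $n^{\ell}$, as
in Silverman's conjecture \cite{Si14} on the positivity of the
canonical height. Thus it has content even when $\delta_f=1$.
\end{enumerate}
\end{remn}

\subsection{Returns to curves}

In positive characteristic, a dense orbit may meet a curve infinitely
often. Theorem~B restricts the maps for which this happens.

\begin{thmC}
In the situation of \emph{Theorem~B}, assume that $\delta_f^{\,r}$ is
not an integer for any integer $r\ge1$. This holds, for instance, if
$f$ is an automorphism with $\delta_f>1$. Then, for every curve
$Y\subset X_{\overline K}$, the set $\{n\ge0\mid f^n(y)\in Y\}$ is
finite.
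\end{thmC}

\begin{remn}
Xie and Yang \cite[Theorem 1.1]{XY} obtain this conclusion for
arbitrary surjective endomorphisms, provided that no ratio of two
consecutive dynamical degrees is a root of an integer; see also the
conjecture of Gao and Yang \cite{GY}. Theorem~C concerns fewer maps,
but it constrains only the first ratio. In particular, any number of
the other ratios may equal $1$.
\end{remn}

\subsection{The method and its limits}

Suppose that a non-zero nef class vanishes on a dense orbit
$\{f^j(V)\}$. Then there are line bundles with arbitrarily many
sections which remain bounded on each $f^j(V)$. Over a finite field,
infinitely many of the $f^j(V)$ pass through one closed point. A
section vanishing to a large order $t$ at that point has multiplicity
proportional to $t$ along these subvarieties, with a constant
independent of $j$. We take its $q$-th Frobenius root, with $q$
comparable to $t$, and let $t$ tend to infinity. The limit gives a
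proper formal subscheme along $V$ which is compatible with the
dynamics. The argument can be repeated inside this formal subscheme, so
it leads to a contradiction when applied to one of minimal dimension.

Bounding sections by their vanishing along a formal subscheme is the
method of the algebraicity theorems of Hartshorne \cite{Ha},
Bogomolov--McQuillan \cite{BM}, and Bost \cite{Bo}. Our tubes are a
function field version of Bost's formal germs of positive size.
Frobenius roots of ideals come from \cite{BMS}, and the use of
Castelnuovo--Mumford regularity to generate Frobenius direct images
uniformly comes from \cite{Ke}, \cite{Mu}. The recurrence of \'etale
maps over finite fields is familiar from \cite{BGT}. The new point is
the compactness of Frobenius roots on a formal neighborhood
(Proposition~\ref{prop:compact}), which takes the place of a zero
estimate.

We do not prove the Kawaguchi--Silverman conjecture over number fields,
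for maps with bad reduction, or for general ramified maps.
Section~\ref{subsect:conj} indicates where the argument stops.

\subsection*{Organization of the paper}
Section~\ref{sect:tubes} contains the formal geometry, and involves no
dynamics. In Section~\ref{sect:dense} we prove a boundedness theorem
for sections of line bundles and deduce Theorem~A. Theorems B and C are
proved in Section~\ref{sect:heights}.

\subsection*{Notation and terminology}
A variety is a geometrically integral separated scheme of finite type
over a field. For a projective variety $X$, we write $N^1(X)$ for the
space of $\RR$-Cartier divisors modulo numerical equivalence, and
$N_1(X)$ for its dual. A class is numerically trivial on a closed
subset if it has degree zero on every curve in that subset. Line
bundles on varieties are written additively. We use the following
standard facts, for $H$ ample and $n=\dim X\ge1$.
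\begin{itemize}
\item A nef class $D$ with $D\cdot H^{n-1}=0$ is zero.
\item (Fujita's vanishing theorem \cite{Fu}, valid in any
characteristic.) There is an integer $a_0\ge0$ such that
$H^i(X,a_0H+N)=0$ for all $i>0$ and all nef line bundles $N$.
\end{itemize}

\section{Formal tubes}\label{sect:tubes}

In this section, $B$ is a smooth projective variety of dimension
$m\ge1$ over a finite field $\FF$ of characteristic $p$. Let $\KK$ be
its function field. We fix a very ample divisor $P$ on $B$ and set
$\deg M=M\cdot P^{m-1}$.

\subsection{Orders of vanishing}

\begin{dfn}
Let $d\ge0$, let $u=(u_1,\dots,u_d)$ be variables, and let $E$ be an
effective divisor on $B$. The \emph{tube} $\fT_{d,E}$ of rank $d$ is
the formal scheme with underlying space $B$ and structure sheaf
\[ \cA=\prod\nolimits_{I}\cO_B(|I|E)\,u^I\subset\KK[[u]], \]
where $I$ runs over the multi-indices. It is the completion of a vector
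bundle over $B$ along the zero section. We identify the zero section
with $B$ and denote its ideal by $\cI$.
\end{dfn}

Each $\cI^l/\cI^{l+1}$ is a direct sum of copies of $\cO_B(lE)$. We
call a non-empty affine open set $U\subset B$ \emph{small} if $E|_U$ is
the divisor of a function $h$. Then $\cA(U)=\cO(U)[[w]]$ with $w=u/h$.
For a closed point $b\in U$, let $(R_b,\fm_b)$ be the completed local
ring of $\cA(U)$ at $b$, so that $R_b=\widehat\cO_{B,b}[[w]]$. The
completed local ring of $\cA(U)$ at the prime ideal $\cI(U)$ is
$\KK[[u]]$.

These rings are Noetherian and have finite Frobenius maps, so they are
excellent by \cite{Ku}. Hence $\cA(U)\to R_b$ and $\cA(U)\to\KK[[u]]$
are regular homomorphisms.

For a coherent ideal $\cJ\subset\cA$, we put
\[ \cJ_b=\cJ(U)R_b,\qquad \cJ_{\KK}=\cJ(U)\KK[[u]]. \]
They do not depend on $U$. By faithful flatness, $\cJ_b$ determines the
localization of $\cJ(U)$ at $b$, and hence its localization at
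$\cI(U)$. Thus, for two coherent ideals,
\begin{equation}\label{eq:generic}
\cJ_b=\cJ'_b\ \text{ for one closed point }b
\quad\Longrightarrow\quad \cJ_{\KK}=\cJ'_{\KK}.
\end{equation}

Let $\sigma$ be a non-zero section of an invertible $\cA$-module $\cL$.
We denote by $\ord_B\sigma$ its $\cI$-adic order, and by $\ord_b\sigma$
the $\fm_b$-adic order of its image in $R_b$ under a local
trivialization. The next lemma plays the role of Liouville's
inequality.

\begin{lem}\label{lem:liouville}
For every closed point $b\in B$,
\[ \ord_b\sigma\le\deg(\cL|_B)+(1+\deg E)\ord_B\sigma. \]
\end{lem}

\begin{proof}
Put $\mu=\ord_B\sigma$. The image of $\sigma$ in
$\cI^\mu\cL/\cI^{\mu+1}\cL$ has a non-zero component
$\tau\in H^0(B,\cL|_B+\mu E)$. Locally, $\tau$ is the coefficient in
$\sigma$ of a monomial $w^I$ of degree $\mu$. So
$\ord_b\sigma\le\mu+\ord_b\tau$. As $P$ is very ample, the multiplicity
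of an effective divisor at a point is at most its degree. Hence
$\ord_b\tau\le\deg(\cL|_B)+\mu\deg E$.
\end{proof}

\subsection{Subtubes}

We need a form of Eisenstein's theorem on the denominators of implicit
functions.

\begin{lem}\label{lem:eisenstein}
Let $\fp\subset\KK[[u]]$ be a proper ideal whose quotient is regular of
dimension $e$. Assume that $\fp$ is generated by $\fp\cap\cA(U)$ for
every small $U$. Then, for every sufficiently large divisor $E'\ge E$,
there is a morphism
\[ \iota\colon\fT_{e,E'}\to\fT_{d,E} \]
over $B$ which respects the zero sections, and which is the closed
immersion defined by $\fp\cap\cA$ over the complement of $E'$. The
induced map of power series rings over $\KK$ has kernel $\fp$.
\end{lem}

\begin{proof}
After renumbering, $\fp$ is generated by series $u_i-\phi_i(u')$ for
$e<i\le d$, where $u'=(u_1,\dots,u_e)$ and $\phi_i\in\KK[[u']]$ has no
constant term. Let $U$, $h$, and $w$ be as above. By assumption, there
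are $G_{e+1},\dots,G_d\in\fp\cap\cA(U)$ such that
\[ \Delta=\det\bigl(\partial G_i/\partial w_l\bigr)_{i,l>e}\big|_{w=0}
\in\cO(U) \]
is not zero. Multiplying by the adjugate matrix, we may assume that
\[ G_i=\Delta w_i+\lambda_i(w_1,\dots,w_e)+(\text{terms of order}\ge2)
\]
with linear forms $\lambda_i$. Substitute $w_l=\Delta^2z_l$ for
$l\le e$ and $w_l=\Delta z_l$ for $l>e$. Then $\Delta^{-2}G_i$ belongs
to $\cO(U)[[z]]$ and has linear part $z_i+\lambda_i(z_1,\dots,z_e)$. By
the formal implicit function theorem, the equations $G_i=0$ have a
solution $z_i=\psi_i(z_1,\dots,z_e)$ with coefficients in $\cO(U)$ and
without constant term. Uniqueness of the solution over $\KK$ gives
\[ \phi_i/h=\Delta\,\psi_i\bigl(u'/(h\Delta^2)\bigr). \]

Cover $B$ by finitely many small open sets, and take $E'\ge E$ with
$E'|_U\ge\operatorname{div}(h\Delta^2)$ on each of them. The
substitution $u_i\mapsto\phi_i(u')$, $i>e$, then maps $\cA$ into the
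structure sheaf of $\fT_{e,E'}$, and this defines $\iota$. Outside
$E'$, the map is the surjection $\cO_B[[u]]\to\cO_B[[u']]$ with kernel
$\fp\cap\cA$.
\end{proof}

The following proposition extracts a subtube from an arbitrary ideal
without losing its local symmetries.

\begin{prop}\label{prop:subtube}
Let $\fk\subset\KK[[u]]$ be a non-zero proper ideal of the form
$\cJ_{\KK}$ for some coherent ideal $\cJ$ on $\fT_{d,E}$. Then there
exist $e<d$, a divisor $E'\ge E$, and a morphism
$\iota\colon\fT_{e,E'}\to\fT_{d,E}$ respecting the zero sections, with
the following properties at every closed point $b\notin E'$.
\begin{enumerate}
\item The map $\iota^*\colon R_b\to R'_b$ of completed local rings is
surjective.
\item Let $\cJ$ be any coherent ideal with $\cJ_{\KK}=\fk$, and let
$\theta$ be a ring automorphism of $R_b$ with $\theta(\cJ_b)=\cJ_b$.
Then a positive power of $\theta$ preserves the kernel of $\iota^*$.
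\end{enumerate}
\end{prop}

\begin{proof}
For an ideal $\fa$ of an excellent ring $R$, put $\fa^{(0)}=\sqrt{\fa}$,
and let $\fa^{(l+1)}$ be the radical ideal of the non-regular locus of
$R/\fa^{(l)}$. These operations commute with automorphisms. They also
commute with extension along regular homomorphisms of excellent rings
(cf.\ \cite[6.5.3, 7.8.3]{EGA}).

The dimension of $\KK[[u]]/\fk^{(l)}$ drops at each step. Let $l$ be
the largest integer for which $\fk^{(l)}$ is proper, and put
$\fp=\fk^{(l)}$. Then $\KK[[u]]/\fp$ is regular, of dimension $e<d$.
For any $\cJ$ with $\cJ_{\KK}=\fk$ and any small $U$, the ideal
$\fc=\cJ(U)^{(l)}$ generates $\fp$. So Lemma~\ref{lem:eisenstein} gives
$E'$ and $\iota$ satisfying (1). We fix them.

Let $b$, $\cJ$, and $\theta$ be as in (2). Take a small $U\ni b$
disjoint from $E'$, and put $\fp_U=\fp\cap\cA(U)$. The kernel of
$\iota^*$ is the prime ideal $\fp_UR_b$, whose contraction to $\cA(U)$
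is $\fp_U$. The ideals $\fc\subset\fp_U$ both generate $\fp$, so they
agree after localization at $\cI(U)$. Since $\fp_U\subset\cI(U)$, it
follows that $\fp_U$ is a minimal prime over $\fc$. A prime ideal lying
between $\fc R_b$ and $\fp_UR_b$ must therefore contract to $\fp_U$,
and so it equals $\fp_UR_b$. Thus $\fp_UR_b$ is a minimal prime over
$\fc R_b=(\cJ_b)^{(l)}$. These minimal primes form a finite set, which
$\theta$ permutes.
\end{proof}

\subsection{Frobenius roots}

Let $q$ be a power of $p$, and let $F$ denote the $q$-th power absolute
Frobenius morphism of $\fT_{d,E}$ or of $B$. For an ideal $\fa$, let
$\fa^{[q]}$ be the ideal generated by the $q$-th powers of its
elements. The $\cA$-module $F_*\cA$ is locally free. Indeed, a local
basis $\{y_\beta\}$ is given by the products of a local basis of
$F_*\cO_B$ with the monomials in $w$ whose exponents are less than $q$.
It is also a basis of $F_*R_b$ over $R_b$.

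\begin{dfn}[cf.\ \cite{BMS}]
For a section $\sigma$ of an invertible $\cA$-module $\cL$, the
coherent ideal $\sigma^{[1/q]}$ is the image of
\[ \mathcal{H}om_{\cA}(F_*\cL,\cA)\to\cA,\qquad
\varphi\mapsto\varphi(\sigma). \]
\end{dfn}

If $\sigma=\sum\sigma_\beta^{\,q}y_\beta$ in a local trivialization,
then $\sigma^{[1/q]}$ is generated by the $\sigma_\beta$. So it is the
smallest ideal $\fa$ with $\sigma\in\fa^{[q]}$, and the same
description holds for $(\sigma^{[1/q]})_b$ in $R_b$. Since
$\cI^{(d+1)q}\subset\cI^{[q]}$ and
$(\fm_b^r)^{[q]}\subset\fm_b^{rq}$, we obtain:

\begin{lem}\label{lem:root}\hfill
\begin{enumerate}
\item If $\ord_B\sigma\ge(d+1)q$, then $\sigma^{[1/q]}\subset\cI$.
\item If $\ord_b\sigma<rq$, then
$(\sigma^{[1/q]})_b\not\subset\fm_b^r$.
\item If $\theta$ is an automorphism of $R_b$, and if two sections
satisfy $\sigma'=\theta(\sigma)$ in $R_b$ up to a unit, then
$(\sigma'^{[1/q]})_b=\theta\bigl((\sigma^{[1/q]})_b\bigr)$.
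\end{enumerate}
\end{lem}

We say that coherent ideals $\cJ^\nu$ \emph{converge} to a coherent
ideal $\cJ$ if, for each $r$, we have $\cJ^\nu+\cI^r=\cJ+\cI^r$ for all
large $\nu$. (Superscripts on $\cJ$ and $\cK$ will always be indices.)
In this case $\cJ^\nu_b+\fm_b^r=\cJ_b+\fm_b^r$ for large $\nu$, since
$\cI_b\subset\fm_b$.

The point of the next proposition is that its hypothesis involves only
the restrictions to $B$. The line bundles themselves may be arbitrary
on the higher infinitesimal neighborhoods.

\begin{prop}\label{prop:compact}
Let $\sigma_\nu$ be sections of invertible sheaves $\cL_\nu$ on a fixed
tube $\fT_{d,E}$, and let $q_\nu$ be powers of $p$ such that
$q_\nu P-\cL_\nu|_B$ is nef. Then the sequence of ideals
$\sigma_\nu^{[1/q_\nu]}$ has a convergent subsequence.
\end{prop}

\begin{proof}
\emph{Step}~1. \emph{For fixed $r$, the ideals
$\sigma_\nu^{[1/q_\nu]}+\cI^r$ form a finite set.}
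We drop the index $\nu$, and put $M=\cL|_B$ and
$\cG=\mathcal{H}om_{\cA}(F_*\cL,\cA)$. We regard $\cA$-modules as
$\cO_B$-modules through $\cO_B\subset\cA$.

The restriction of $F_*\cL$ to $B$ is $F_*(\cL/\cI^{[q]}\cL)$. This is
a successive extension of the locally free sheaves $F_*\cO_B(M+lE)$
with $0\le l\le dq$. Duality for the finite flat morphism $F$ gives
\[ (F_*\cO_B(N))^\vee\simeq F_*\cO_B(-N-(q-1)K_B) \]
for any divisor $N$. Moreover, $\cI^i\cG/\cI^{i+1}\cG$ is a direct sum
of copies of $\cG|_B\otimes\cO_B(iE)$. Hence, for an integer $a$, the
sheaf $(\cG/\cI^r\cG)\otimes\cO_B(aP)$ is a successive extension of
sheaves $F_*\cO_B(T)$, where
\[ T=qaP-M+(qi-l)E-(q-1)K_B,\qquad 0\le i<r,\quad 0\le l\le dq. \]

Choose an integer $c\ge0$ such that $cP\pm E$ and $cP-K_B$ are nef, and
let $a_0$ be the constant in Fujita's theorem for $(B,P)$. Since $qP-M$
is nef and $|qi-l|\le q(r+d)$, the divisor $T-a_0P$ is nef whenever
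\[ a\ge a_1:=a_0+1+c(r+d+1). \]
So $(\cG/\cI^r\cG)\otimes\cO_B(aP)$ has no higher cohomology for
$a\ge a_1$. By Castelnuovo--Mumford regularity, it is globally
generated for $a=a_1+m$. This number is independent of $\nu$.

The subsheaf $(\sigma^{[1/q]}+\cI^r)/\cI^r$ of $\cA/\cI^r$ is a
quotient of $\cG/\cI^r\cG$. After the same twist it is globally
generated, so it is determined by a subspace of
\[ H^0\bigl(B,(\cA/\cI^r)\otimes\cO_B((a_1+m)P)\bigr). \]
This is a finite set, because $\FF$ is finite.

\emph{Step}~2. By Step~1 and a diagonal argument, we may assume that,
for every $r$, the ideal $\sigma_\nu^{[1/q_\nu]}+\cI^r$ is independent
of $\nu$ for large $\nu$. The images of these stable values in the
sheaves $\cA/\cI^r$ form a projective system with surjective transition
maps. Let $\cJ\subset\cA$ be its limit. For a small $U$, the ideal
$\cJ(U)$ maps onto the prescribed ideal of each $\cA(U)/\cI(U)^r$. For
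a small $U'\subset U$, the ideals $\cJ(U)\cA(U')$ and $\cJ(U')$ agree
modulo every power of $\cI$, and hence are equal. Thus $\cJ$ is
coherent, and it is the required limit.
\end{proof}

\section{The case of a dense orbit}\label{sect:dense}

We keep the notation of Section~\ref{sect:tubes}. Let $X$ be a
projective variety over $\FF$, let $f\colon X\to X$ be a surjective
endomorphism, and let $x\colon B\to X$ be a morphism. Put
$x_j=f^j\circ x$. Let $\Omega$ be the set of closed points $b\in B$
such that $f$ is \'etale at $x_j(b)$ for all $j\ge0$. In Sections
\ref{subsect:recurrent} and \ref{subsect:bounded} we assume:
\begin{enumerate}
\item[(a)] $\bigcup_{j\ge0}x_j(B)$ is Zariski dense in $X$.
\item[(b)] $\Omega$ is Zariski dense in $B$.
\end{enumerate}
Condition (b) is automatic when $f$ is \'etale.

We note that $\bigcup_{j\ge0}x_{i+jN}(B)$ is dense for any $i\ge0$ and
$N\ge1$. Indeed, if $W$ is its closure, then (a) and the surjectivity
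of $f^i$ give $X=W\cup f(W)\cup\dots\cup f^{N-1}(W)$. Hence
$\dim W=\dim X$.

\subsection{Recurrent tubes}\label{subsect:recurrent}

\begin{dfn}
A \emph{recurrent tube} of rank $d$ is a morphism
$\Phi\colon\fT_{d,E}\to X$ over $\FF$ with $\Phi|_B=x$ which has the
following property. For every $b\in\Omega$ outside $E$, there exist
integers $i\ge0$, $N\ge1$ and an automorphism $g$ of $\Spec R_b$ such
that
\[ f^i\circ\Phi\circ g=f^{i+N}\circ\Phi\quad\text{on }\Spec R_b. \]
We call $(i,N,g)$ a \emph{return} at $b$.
\end{dfn}

If $(i,N,g)$ is a return at $b$, then so is $(i',aN,g^a)$ for all
$i'\ge i$ and $a\ge1$.

\begin{lem}\label{lem:exist}
A recurrent tube exists.
\end{lem}

\begin{proof}
Let $\eta$ be the generic point of $B$. By (b), every $f^j$ is \'etale
at $x(\eta)$. If $x(\eta)$ were a singular point of $X$, then all the
$x_j(B)$ would lie in $\Sing X$, contrary to (a). So $x(\eta)$ is a
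smooth point.

Embed $X$ in $\PP^d$. Write $x=(z_0:\dots:z_d)$ with sections $z_l$ of
$x^*\cO(1)$, numbered so that $z_0\ne0$. Consider the morphism
\[ \Psi=(z_0:z_1+z_0u_1:\dots:z_d+z_0u_d)\colon\fT_{d,0}\to\PP^d. \]
Over $\{z_0\ne0\}$, it identifies $\fT_{d,0}$ with the completion of
$\PP^d\times B$ along the graph of $x$. Let $\cJ$ be the coherent ideal
generated by the pullback of the ideal of $X$. Then
$\KK[[u]]/\cJ_{\KK}$ is the completed local ring of $X_{\KK}$ at a
smooth rational point. Lemma~\ref{lem:eisenstein} gives
$\iota\colon\fT_{n,E}\to\fT_{d,0}$ with $n=\dim X$, and
$\Phi=\Psi\circ\iota$ factors through $X$. We take $E$ so large that it
contains $\{z_0=0\}$ and $x^{-1}(\Sing X)$.

Let $b\in\Omega$ lie outside $E$, and let $\beta_j\in X\times B$ be the
point over $b$ on the graph of $x_j$. The map
$\widehat\cO_{X\times B,\beta_0}\to R_b$ is a surjection of regular
local rings of the same dimension, so it is an isomorphism. All the
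$\beta_j$ have the same residue field as $b$. Therefore $f\times\id$,
being \'etale at $\beta_j$, identifies the completed local rings at
$\beta_j$ and $\beta_{j+1}$. As that residue field is finite,
$\beta_i=\beta_{i+N}$ for some $i\ge0$ and $N\ge1$. The automorphism
$g=(f^i\times\id)^{-1}\circ(f^{i+N}\times\id)$ of $\Spec R_b$ gives a
return at $b$.
\end{proof}

\subsection{Boundedness of sections}\label{subsect:bounded}

\begin{thm}\label{thm:bounded}
Assume \emph{(a)} and \emph{(b)}. Let $(L_\nu)$ be a sequence of line
bundles on $X$ such that, for each fixed $j$, the classes $x_j^*L_\nu$
are bounded in $N^1(B)$. Then the numbers $h^0(X,L_\nu)$ are bounded.
\end{thm}

\begin{proof}
Suppose not. We may assume that $h^0(X,L_\nu)\to\infty$. By
Lemma~\ref{lem:exist}, we can choose a recurrent tube
$\Phi\colon\fT_{d,E}\to X$ of minimal rank. We shall construct one of
smaller rank.

\emph{Step}~1. \emph{Auxiliary sections.}
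Fix $o\in\Omega$ outside $E$ and a return $(i,N,g)$ at $o$. Put
\[ \Phi_j=f^{i+jN}\circ\Phi\colon\fT_{d,E}\to X\qquad(j\ge0). \]
It is essential that all these morphisms are defined on the same tube.
On $\Spec R_o$ we have $\Phi_j=\Phi_0\circ g^j$.

Let $s$ be a section of a line bundle on $X$ such that $\Phi_0^*s$ is
zero in $R_o$. Then every $\Phi_j^*s$ is zero in $R_o$. So $s$ vanishes
on all the $x_{i+jN}(B)$, and hence $s=0$. Thus $\Phi_0^*$ embeds
$H^0(X,L_\nu)$ in $R_o$. Since each $R_o/\fm_o^t$ has finite dimension
over $\FF$, there are non-zero sections $s_\nu\in H^0(X,L_\nu)$ such
that the finite numbers $t_\nu=\ord_o\Phi_0^*s_\nu$ tend to infinity.
Put $\sigma_{\nu,j}=\Phi_j^*s_\nu$. As $g$ is an automorphism,
\[ \ord_o\sigma_{\nu,j}=t_\nu\quad\text{for all }j. \]

\emph{Step}~2. \emph{Limits of their roots.}
Put $\gamma=1+\deg E$ and $r_0=2p\gamma(d+1)$. For large $\nu$, let
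$q_\nu$ be the power of $p$ determined by
\[ 2\gamma(d+1)q_\nu\le t_\nu<r_0q_\nu. \]
Then $q_\nu\to\infty$. Define
$\cJ^{\nu,j}=\sigma_{\nu,j}^{[1/q_\nu]}$.

Fix $j$. The classes $M_{\nu,j}=(\Phi_j^*L_\nu)|_B=x_{i+jN}^*L_\nu$ are
bounded. So, for large $\nu$, the class $q_\nu P-M_{\nu,j}$ is nef and
$\deg M_{\nu,j}\le t_\nu/2$. Lemma~\ref{lem:liouville} then gives
\[ \ord_B\sigma_{\nu,j}\ge t_\nu/(2\gamma)\ge(d+1)q_\nu. \]
(This is already absurd if $d=0$.) By Lemma~\ref{lem:root}, we have
$\cJ^{\nu,j}\subset\cI$ and $\cJ^{\nu,j}_o\not\subset\fm_o^{r_0}$.

By Proposition~\ref{prop:compact} and a diagonal argument, we may
assume that, for every $j$, the ideals $\cJ^{\nu,j}$ converge to a
coherent ideal $\cJ^j$ as $\nu\to\infty$. The two properties pass to
the limit:
\begin{equation}\label{eq:nontrivial}
\cJ^j\subset\cI,\qquad \cJ^j_o\not\subset\fm_o^{r_0}.
\end{equation}

\emph{Step}~3. \emph{Invariance.}
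Let $b\in\Omega$ lie outside $E$. We can choose a return at $b$ of the
form $(i+j_bN,\,a_bN,\,g_b)$ with $j_b\ge0$ and $a_b\ge1$. For $b=o$ we
take $j_o=0$, $a_o=1$, and $g_o=g$. For $j\ge j_b$, we have
$\Phi_j\circ g_b=\Phi_{j+a_b}$ on $\Spec R_b$. So
$g_b^*(\cJ^{\nu,j}_b)=\cJ^{\nu,j+a_b}_b$ by Lemma~\ref{lem:root}\,(3).
Letting $\nu\to\infty$, we see that $g_b^*(\cJ^j_b)$ and
$\cJ^{j+a_b}_b$ agree modulo every power of $\fm_b$. Hence
\[ g_b^*(\cJ^j_b)=\cJ^{j+a_b}_b\qquad(j\ge j_b). \]

Put $\cK^l=\sum_{j\ge l}\cJ^j$. This is a finite sum, and so a coherent
ideal, because the tube is Noetherian. For $l\ge j_b$ we get
$g_b^*(\cK^l_b)=\cK^{l+a_b}_b\subset\cK^l_b$. Now an automorphism
$\theta$ of a Noetherian ring cannot map an ideal $\fa$ strictly into
itself, as the chain
$\fa\subset\theta^{-1}\fa\subset\theta^{-2}\fa\subset\cdots$ would then
be strictly increasing. Therefore
\begin{equation}\label{eq:invariant}
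g_b^*(\cK^l_b)=\cK^{l+a_b}_b=\cK^l_b\qquad(l\ge j_b).
\end{equation}
For $b=o$, this shows that $\cK^l_o$ is independent of $l$. By
\eqref{eq:generic}, the ideal $\fk=\cK^l_{\KK}$ is independent of $l$
as well. It is proper and non-zero by \eqref{eq:nontrivial}.

\emph{Step}~4. \emph{Descent of the rank.}
Let $\iota\colon\fT_{e,E'}\to\fT_{d,E}$, with $e<d$, be given by
Proposition~\ref{prop:subtube} for $\fk$. Put $\Phi'=\Phi\circ\iota$,
so that $\Phi'|_B=x$. Let $b\in\Omega$ lie outside $E'$. By
\eqref{eq:invariant}, part (2) of that proposition applies to
$\cK^{j_b}$ and $g_b^*$. So a power $g_b^a$ restricts to an
automorphism $g'$ of the closed subscheme
$\Spec R'_b\subset\Spec R_b$. Then $(i+j_bN,\,aa_bN,\,g')$ is a return
of $\Phi'$ at $b$. Thus $\Phi'$ is a recurrent tube of rank $e<d$,
which contradicts the choice of $\Phi$.
\end{proof}

\subsection{Proof of Theorem A}

If $V$ is a point, then its orbit is finite and there is nothing to
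prove. So let $\dim V\ge1$.

\emph{Step}~1. \emph{The case $Z=X$.}
Put $n=\dim X$. By de Jong's theorem \cite{dJ}, there is a surjective
morphism $x\colon B\to V$ from a smooth projective variety. Choose a
very ample $H$ on $X$, and line bundles whose classes form a basis of
$N^1(X)$. These data, together with $X$ and $f$, are defined over a
finite field $\FF$. Conditions (a) and (b) hold.

For $\nu\ge1$, let $M_\nu$ be an integral combination of the chosen
line bundles such that $M_\nu-\nu D$ remains bounded in $N^1(X)$. Since
$x_j^*D$ is numerically trivial, Theorem~\ref{thm:bounded} shows that
$h^0(X,M_\nu+aH)$ is bounded in $\nu$ for each integer $a$.

Since $D$ is nef, a single multiple of $H$ can be added to all the
$M_\nu$ to make them nef. By Fujita's theorem, there is an $a_1$ such
that
\[ h^0(X,M_\nu+aH)=\chi(X,M_\nu+aH)
\quad\text{for all }\nu\text{ and all }a\ge a_1. \]
The right-hand side is a polynomial in $a$ of degree $n$. Its values at
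$a_1,\dots,a_1+n$ are bounded in $\nu$, and hence so are its
coefficients. The coefficient of $a^{n-1}$ is
\[ \frac{M_\nu\cdot H^{n-1}}{(n-1)!}+O(1)
=\nu\,\frac{D\cdot H^{n-1}}{(n-1)!}+O(1). \]
Thus $D\cdot H^{n-1}=0$, and the nef class $D$ is zero.

\emph{Step}~2. \emph{The general case.}
Let $Z_l$ be the closure of $\bigcup_{j\ge l}f^j(V)$. These closed sets
decrease, and $f(Z_l)=Z_{l+1}$. Fix $l$ with $f(Z_l)=Z_l$. As $Z$ is
the union of $Z_l$ and finitely many $f^j(V)$, it suffices to show that
$D$ is numerically trivial on each irreducible component $W$ of $Z_l$.

The map $f$ permutes these components, so some $f^N$ maps each of them
onto itself. The closures of the sets $\bigcup_{j\ge0}f^{i+jN}(V)$, for
$l\le i<l+N$, cover $Z_l$, and each lies in a single component. Hence
$W$ is one of these closures, for some $i$.

Let $\widetilde W\to W$ be the normalization. Its base change by the
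\'etale morphism $f^N\colon X\to X$ is the normalization of
$f^{-N}(W)$, and $W$ is an irreducible component of $f^{-N}(W)$. So
$f^N$ induces an \'etale endomorphism of $\widetilde W$. Any subvariety
of $\widetilde W$ mapping onto $f^i(V)$ has a dense orbit. By Step~1,
the pullback of $D$ to $\widetilde W$ is numerically trivial, and hence
so is $D|_W$. \qed

\begin{cor}\label{cor:big}
Let $f$ be an \'etale endomorphism of a projective variety $X$ over
$k$, and put $\rho=\dim N^1(X)$. Let $V\subset X$ be a subvariety of
dimension $s\ge1$ with dense orbit, and let $A$ be a nef and big
divisor on $V$. Put $c=A^{s-1}\cdot V\in N_1(X)$. Then
\[ c+f_*c+\dots+f_*^{\rho-1}c \]
is positive on every non-zero nef class. In other words, it lies in the
interior of the cone of curves.
\end{cor}

\begin{proof}
Suppose that this class vanishes on a nef class $D$. The numbers
$(f^j)^*D\cdot c$ are non-negative, so they vanish for $j<\rho$. By the
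Cayley--Hamilton theorem they vanish for all $j$. Let $H$ be ample on
$V$, and take a rational $\varepsilon>0$ such that $A-\varepsilon H$ is
$\QQ$-linearly equivalent to an effective divisor. Replacing the
factors $A$ by $\varepsilon H$ one at a time, we get
\[ 0=(f^j)^*D|_V\cdot A^{s-1}
\ge\varepsilon^{s-1}\,(f^j)^*D|_V\cdot H^{s-1}\ge0. \]
So $(f^j)^*D$ is numerically trivial on $V$, which means that $D$ is
numerically trivial on $f^j(V)$. By Theorem~A, $D=0$.
\end{proof}

\section{Heights along dense orbits}\label{sect:heights}

We use the notation of Section~\ref{subsect:heights}. To a point
$y\in X(\overline K)$ we attach the class
\[ c(y)=\frac{(\pi^*Q)^{s-1}\cdot V_y}{[K(y):K]}\in N_1(\cX). \]
For a line bundle $L$ on $\cX$, the function $y\mapsto L\cdot c(y)$ is
a Weil height for $L|_X$, and $h(y)=H\cdot c(y)$. Since
$\pi\circ f=\pi$, the projection formula gives $f_*c(y)=c(f(y))$. Hence
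\begin{equation}\label{eq:height}
h(f^n(y))=(f^n)^*H\cdot c(y).
\end{equation}

\subsection{Proof of Theorem B}

The subvariety $V_y$ has dense orbit in $\cX$. The divisor $\pi^*Q$ is
nef and big on $V_y$, because $V_y\to S$ is generically finite. By
Corollary~\ref{cor:big}, the linear form
\[ \Lambda(D)=\sum\nolimits_{j=0}^{\rho-1}(f^j)^*D\cdot c(y),\qquad
\rho=\dim N^1(\cX), \]
is positive on all non-zero nef classes. So is the linear form
$D\mapsto D\cdot H^{\dim\cX-1}$. As the nef cone is closed, the ratio
of these two forms on it lies between two positive constants. Taking
$D=(f^n)^*H$ and using \eqref{eq:height}, we obtain
\[ \sum\nolimits_{j=0}^{\rho-1}h(f^{n+j}(y))\asymp\deg_H(f^n). \]
Choose $C_1$ such that $C_1H-\sum_{j<\rho}(f^j)^*H$ is nef. Pairing
this class with $c(f^n(y))$, we see that the sum on the left lies
between $h(f^n(y))$ and $C_1h(f^n(y))$. This proves the inequalities of
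Theorem~B. Taking $n$-th roots gives $\alpha_f(y)=\delta_f$. \qed

\subsection{Proof of Theorem C}

The number $\delta_f$ is an eigenvalue of $f^*$, since $f^*$ preserves
the nef cone. If $f$ is an automorphism, it is therefore an algebraic
unit, and no power of it is an integer greater than $1$. This justifies
the example in the statement.

In general, the hypothesis implies $\delta_f>1$. Put $c_n=f_*^nc(y)$.
By Theorem~B, there is an $\varepsilon>0$ with
\begin{equation}\label{eq:lower}
H\cdot c_n\ge\varepsilon\,\delta_f^{\,n}\quad\text{for all }n.
\end{equation}
Suppose that $f^n(y)\in Y$ for all $n$ in an infinite set $\Theta$. We
may assume that $Y$ is closed and irreducible. Let $\xi\in N_1(\cX)$ be
the non-zero rational class defined by
\[ L\cdot\xi=\deg(L|_Y)/\deg(H|_Y). \]
Let $L$ be a line bundle on $\cX$ and let $a>L\cdot\xi$ be rational.
Then $aH-L$ is ample on $Y$, so its height is bounded below on
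$Y(\overline K)$. We apply this to $L$ and to $-L$. Since
$H\cdot c_n\to\infty$, it follows that
\[ \xi=\lim_{n\in\Theta,\ n\to\infty}\frac{c_n}{H\cdot c_n}. \]

Decompose $N_1(\cX)\otimes\CC$ into the generalized eigenspaces of
$f_*$. The components of $c_n$ for the eigenvalues of modulus less than
$\delta_f$ are $o(\delta_f^{\,n})$. By \eqref{eq:lower}, the
corresponding components of $\xi$ vanish. Let $r\ge1$ be the dimension
of the $\QQ$-vector space spanned by the classes $f_*^j\xi$. All
eigenvalues of $f_*$ on this space have modulus $\delta_f$, and $f_*$
preserves a lattice in it. So its determinant there is an integer of
absolute value $\delta_f^{\,r}$, contrary to the hypothesis. \qed

\subsection{Conjectural discussion}\label{subsect:conj}

We expect that ramification is no obstacle to Theorem~A.

\begin{conj}\label{conj:ramified}
Theorem~A holds for every surjective endomorphism of a projective
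variety over $k$.
\end{conj}

For a dense orbit, \'etaleness was used only through condition (b) of
Section~\ref{sect:dense}. So Conjecture~\ref{conj:ramified}, and with
it Theorem~B, holds for a dense orbit whenever a Zariski dense set of
closed points of $V$ have orbits avoiding the non-\'etale locus. This
is the case if $f$ is \'etale on an open set $U$ which meets $V$ and
satisfies $f(U)\subset U$. We do not know how to proceed when every
orbit of a closed point meets the non-\'etale locus.

Good reduction enters in Step~1 of the proof of
Theorem~\ref{thm:bounded}, where all the maps $f^j\circ\Phi$ are
defined on one tube. If $f$ has indeterminacy in some fibers, the
divisor $E$ has to grow with $j$, and the lower bound for the
multiplicities in Step~2 is no longer uniform. Over a number field, the
expansion of $f$ at the archimedean places has the same effect. These
cases remain open.

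\end{document}
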